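\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\gl}{\mathfrak{gl}}
\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\lv}{\mathfrak l}
\newcommand{\uu}{\mathfrak u}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\bd}{\boldsymbol d}
\newcommand{\be}{\boldsymbol e}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Var}{\operatorname{Var}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Associated varieties and periodic layers]{Associated varieties of simple affine vertex algebras of type A and periodic layers}
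\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the associated variety of the simple affine vertex algebra $L_k(\sl_N)$ for all $N$ and all levels $k=-N+p/q$ above the critical one. At integer levels this proves the conjecture of Shan, Yan and Zhao in type A. We realize $L_k(\sl_N)$ inside a product of admissible vertex algebras and free fields, and compute the annihilator of every irreducible highest weight module from a periodic sequence.
\end{abstract}

\maketitle

\section{Introduction}
The associated variety is the basic geometric invariant of a vertex algebra. It governs finiteness and modularity properties \cite{AK}, it decides which Drinfeld--Sokolov reductions vanish \cite{A1}, and for vertex algebras coming from four-dimensional field theories it is expected to be the Higgs branch \cite{BR}. Computing it for the simple affine vertex algebras $L_k(\g)$ is a well-known open problem. The difficulty is that, away from admissible levels, there is no general description of the maximal ideal of the universal algebra $V^k(\g)$.

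In this paper, we solve the problem for $\sl_N$. If $k+N\notin\mathbb Q_{\geq0}$, then $V^k(\sl_N)$ is simple \cite{GK} and the variety is $\sl_N$. If $k=-N$, the variety is the nilpotent cone, see \cite{A1}. So let
$$
k=-N+p/q,\qquad N=ap+b,\qquad 0\leq b<p,
$$
where $p,q$ are coprime positive integers. We prove the following, see Theorem \ref{main thm}.

\medskip
{\it The associated variety of $L_k(\sl_N)$ is the closure of the set of traceless matrices conjugate to a block diagonal matrix with $a$ blocks of size $p$ and one block of size $b$, in which each block $X_i$ satisfies $(X_i-c_i)^q=0$ for some $c_i\in\C$.}
\medskip

In particular, the variety is irreducible, and $L_k(\sl_N)$ is quasi-lisse at a non-critical level only if the level is admissible.

The admissible case $p\geq N$ is a theorem of Arakawa \cite{A1}, and we use it. For $p=1$ the universal algebra is simple \cite{GK}, and for $p>1$ the variety is a proper subset of $\sl_N$ \cite{AJM}. In the range $1<p<N$, to our knowledge, it has been computed only in special families: for $L_{-1}(\sl_N)$ and $L_{-m}(\sl_{2m})$ by Arakawa and Moreau \cite{AM}, and for $N=3$ by Jiang and Song \cite{JS}. These works use singular vectors; see \cite{Jin} for recent results on maximal ideals. Shan, Yan and Zhao \cite{SYZ} conjectured the answer at integer levels in simply laced types, and related the problem to cells in affine Weyl groups. The case $q=1$ of our theorem is their conjecture for $\sl_N$. We do not treat other types, where new phenomena occur \cite{AV}.

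\medskip

Our argument resembles the construction of MacMahon modules by Bezerra and Mukhin \cite{BM}, which extends \cite{FJMM}. There, an irreducible module is cut out of a product of simple layers, and each layer is an infinite wedge of periodic representations. A continuous parameter appears in a limit of a discrete one, a special level prohibits a box, and modules are recognized by their characters. Similar features appear here for $\widehat\sl_N$. No statement about toroidal algebras is needed.

We write a highest weight as a periodic sequence, and call its decreasing periodic subsequences {\it layers}. The level prohibits layers with more than $p$ entries per period. For example, the vacuum of $\widehat\sl_5$ at level $-3$, where $p=2$ and $q=1$, has three layers, shown as rows:
$$
\begin{array}{c|ccccc|ccccc|ccccc|c}
\cdots&5&4& & & &3&2& & & &1&0& & & &\cdots\\
\cdots& & &3&2& & & &1&0& & & &-1&-2& &\cdots\\
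\cdots& & & & &1& & & & &-1& & & & &-3&\cdots
\end{array}
$$
In general, the layers define a partition $\bd$ of $N$, which here is $(2,2,1)$. We show that layers can be moved arbitrarily far apart without changing the annihilator of the module in $V^k(\sl_N)$. In the limit, their positions become the eigenvalues $c_i$. It follows that the annihilator is the kernel of a homomorphism to a product of admissible vertex algebras, one for each layer, and free fields. A comparison of characters then shows which of these kernels is the maximal ideal. No singular vector has to be computed.

Several ingredients have earlier sources. The passage from twisting functors to cells is classical in the theory of primitive ideals, see \cite{AS}. Operations preserving the class of $L_k(\g)$-modules were used in \cite{A3}, and results relating these modules to cells have been announced by Dhillon and Faergeman, see \cite{SYZ}. Section \ref{layer sec} is close in spirit to irregular Wakimoto modules \cite{Fe} and to the completions of \cite{Lo}. Growth of characters was used to identify vertex algebras in \cite{AvEM}. The Levi subalgebra of type $(p^a,b)$ plays a parallel role for tilting modules \cite{BEEO}.

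\medskip

Section \ref{affine sec} fixes notation and states the known results on affine vertex algebras that we need. Section \ref{layer sec} studies products of layers, and Section \ref{seq sec} develops the combinatorics of periodic sequences. Section \ref{var sec} describes annihilators and the varieties of all quotients of $V^k(\sl_N)$. Section \ref{char sec} compares characters and completes the proof.

\section{Affine vertex algebras}\label{affine sec}
We work over $\C$. Fix coprime $p,q\in\Z_{>0}$ and set $\psi=p/q$. Let $\g=\gl_N$ and $G=GL_N$. We identify $\g^*$ with $\g$ by the trace form.

\subsection{Partitions and matrices}
We write $\mu'$ for the transpose of a partition $\mu$, and $\geq$ for the dominance order. A composition $\bd=(d_1,\dots,d_r)$ of $N$ is called {\it bounded} if all $d_i\leq p$. Let $\lv_{\bd}\subset\g$ be the block diagonal subalgebra of type $\bd$. Split each $d_i$ into $q$ non-negative integers differing by at most one, and let $\nu(\bd)$ be the partition formed by all these integers.

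Set
$$
Y_n=\{X\in\gl_n\ |\ (X-c)^q=0\text{ for some }c\in\C\},\qquad Y_{\bd}=\prod_iY_{d_i}\subset\lv_{\bd},\qquad Z_{\bd}=\overline{G\cdot Y_{\bd}}.
$$
The variety $Z_{\bd}$ does not depend on the order of the parts.

\begin{lem}\label{Z lem}
Let $\nu=\nu(\bd)$.
\begin{enumerate}
\item The variety $Z_{\bd}$ is irreducible of dimension $N^2+r-\sum_j\nu_j^2$.
\item A nilpotent matrix of Jordan type $\mu'$ lies in $Z_{\bd}$ if and only if $\mu\geq\nu$.
\item If $\bd$ is a partition and $\mu_1+\dots+\mu_{jq}\geq d_1+\dots+d_j$ for all $j$, then $\mu\geq\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
Recall that $\mu\geq\nu$ if and only if a nilpotent matrix of type $\mu'$ preserves a flag with quotients of dimensions $\nu_j$, in any prescribed order, and acts by zero on these quotients. In particular, $\{X\in\gl_n\,|\,X^q=0\}$ is the closure of the orbit of type $\nu(n)'$, and has dimension $n^2-\sum_j\nu(n)_j^2$. The blocks of a generic element of $Y_{\bd}$ have distinct eigenvalues, so $\dim Z_{\bd}=\dim\g/\lv_{\bd}+\dim Y_{\bd}$. This gives (1).

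The conjugates of block triangular matrices with diagonal part in $Y_{\bd}$ form an irreducible set, which is closed since flag varieties are complete. Its generic element is conjugate to an element of $Y_{\bd}$. So this set is $Z_{\bd}$, and (2) follows by refining or coarsening flags.

Write $t_+=\max(t,0)$. Under the assumption of (3), for every $h\in\Z_{\geq0}$,
$$
\sum_j(\nu_j-h)_+=\sum_i(d_i-qh)_+=\max_{j\geq0}\,(d_1+\dots+d_j-jqh)\leq\sum_j(\mu_j-h)_+.
$$
These inequalities are equivalent to $\mu\geq\nu$.
\end{proof}

\subsection{Definition of $V_N$ and $L_N$}
Let $\gh$ be the affinization of $\g$ with the relations
$$
[\xi_{(m)},\eta_{(n)}]=[\xi,\eta]_{(m+n)}+m\delta_{m+n,0}\big((\psi-N)\tr\xi\eta+\tr\xi\,\tr\eta\big),
$$
and let $V_N$ be its vacuum vertex algebra. Then $V_N=V^k(\sl_N)\otimes\pi$, where $k=\psi-N$ and $\pi$ is a non-degenerate Heisenberg vertex algebra of rank one. The ideals of $V_N$ are its $\gh$-submodules. They are graded, and each is the tensor product of $\pi$ with an ideal of $V^k(\sl_N)$. There is a unique maximal proper ideal, with quotient $L_N=L_k(\sl_N)\otimes\pi$.

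We use the same $\psi$ for all ranks, and set $V_{\bd}=\bigotimes_iV_{d_i}$ and $L_{\bd}=\bigotimes_iL_{d_i}$.

The {\it associated variety} $\X(A)$ of a vertex algebra $A$ is the maximal spectrum of $A/A_{(-2)}A$. We have $\X(V_N)=\g$. A matrix $X$ defines a linear functional $\omega_X$ on $V_N$ by evaluation, and
$$
\X(V_N/I)=\{X\in\g\ |\ \omega_X(I)=0\}.
$$
This set is closed and $G$-stable, and it is stable under adding scalar matrices.

\subsection{Generalities on the $V_N$-modules}
For $x\in\C^N$, let $\bar L(x)$ be the irreducible $\g$-module of highest weight $(x_1+1,\dots,x_N+N)$. Thus $x$ is the $\rho$-shifted highest weight. Let $L(x)$ and $M(x)$ be the corresponding irreducible and Verma modules over $\gh$, graded by the Sugawara operator. The {\it annihilator} $\Ann L(x)$ is the ideal of all $v\in V_N$ whose fields vanish on $L(x)$. It does not change when a constant is added to all $x_i$.

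We need three results on admissible levels. Let $n\leq p$.
\begin{itemize}
\item[(A1)] We have $\X(L_n)=Y_n$, see \cite{A1}.
\item[(A2)] If $x_i-x_{i+1}\in\Z_{>0}$ for $1\leq i<n$ and $x_1-x_n<p$, then $L(x)$ is an $L_n$-module, see \cite{A3}.
\item[(A3)] The graded dimension $\chi(L_n;z)$ satisfies, see \cite{KW}, \cite{AvEM},
$$
\lim_{t\to0^+}\frac{6t}{\pi^2}\log\chi(L_n;e^{-t})=n^2-\frac{n^3-n}{pq}.
$$
\end{itemize}

The Zhu algebra of $V_N/I$ is $U(\g)/[I]$ for a two-sided ideal $[I]$, and $I\subset\Ann L(x)$ if and only if $[I]\bar L(x)=0$. For an ideal $J\subset U(\g)$, let $\Var J\subset\g$ be the zero set of $\gr J$. We have, see \cite{A2},
\begin{equation}\label{Zhu}
\Var[I]\subset\X(V_N/I).
\end{equation}

Call a subsequence of $(x_1,\dots,x_N)$ a {\it chain} if each entry exceeds the next one by a positive integer. Define a partition $\mu(x)$ by letting $\mu_1+\dots+\mu_j$ be the largest size of a union of $j$ chains. By Joseph's theorem, $\Var\Ann_{U(\g)}\bar L(x)$ is the closure of the nilpotent orbit of type $\mu(x)'$. See \cite{BMW} for the statement for arbitrary $x$ in terms of the Robinson--Schensted algorithm; our form follows by Greene's theorem.

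\begin{lem}\label{nilp lem}
Let $f\in\X(V_N/I)$ be nilpotent of Jordan type $\mu'$. Then there exists $x$ such that $I\subset\Ann L(x)$ and $\mu\geq\mu(x)$.
\end{lem}
\begin{proof}
We may discard $\pi$. Let $A$ be the corresponding quotient of $V^k(\sl_N)$, and let $H_f$ be the Drinfeld--Sokolov reduction. By \cite{A1}, $f\in\X(A)$ implies $H_f(A)\neq0$. By \cite[Theorem 8.1]{A2}, see also \cite{AvE}, the Zhu algebra of $H_f(A)$ is the reduction $H_f(U(\sl_N)/[I])$, a quotient of the finite W-algebra.

In type A every $f$ has an even good grading \cite{EK}. With this grading $H_f(A)$ is $\Z_{\geq0}$-graded, and its vacuum spans a module over its Zhu algebra. (For the Dynkin grading, one twists the vacuum module by the current relating the two gradings.) The Skryabin equivalence turns this module into an irreducible Whittaker module killed by $[I]$. Its annihilator $J$ is primitive and $f\in\Var J$, see \cite{Lo}, \cite{A2}. By Duflo's theorem, $J$ is the annihilator of some $\bar L(x)$. Now apply Joseph's theorem.
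\end{proof}

\section{Products of layers}\label{layer sec}
\subsection{The Wakimoto homomorphism}
Let $\bd$ be a composition of $N$, and write $\g=\uu^-\oplus\lv_{\bd}\oplus\uu$. Let $B_{\bd}$ be the $\beta\gamma$-system with $M=\dim\uu$ pairs of generators $\beta_i,\gamma_i$, of weights $1$ and $0$. By \cite[Section 6.3]{Fr}, there is a homomorphism of graded vertex algebras
$$
\varphi=\varphi_{\bd}:\ V_N\to B_{\bd}\otimes V_{\bd}
$$
with the following properties.
\begin{itemize}
\item[(W1)] For $\xi\in\g$, the field $\varphi(\xi)$ is a sum of normally ordered terms $P(\gamma)\beta_i$, $P(\gamma)\partial\gamma_i$ and $P(\gamma)\eta$, with polynomials $P$ and $\eta\in\lv_{\bd}$.
\item[(W2)] The induced map of associated varieties is the moment map
$$
\C^{2M}\times\lv_{\bd}\cong\exp(\uu)\times\uu^-\times\lv_{\bd}\to\g,\qquad(u,T,X)\mapsto u(X+T)u^{-1},
$$
where $\beta=\gamma=0$ corresponds to $u=1$, $T=0$.
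\item[(W3)] If $v$ is a highest weight vector of a $V_{\bd}$-module, then $|0\rangle\otimes v$ is a highest weight vector for $\gh$, with the same weight for the diagonal matrices.
\end{itemize}

\subsection{A density lemma}
Fix $X=\operatorname{diag}(X_1,\dots,X_r)\in\lv_{\bd}$ such that different blocks have no common eigenvalue. Set $\V=B_{\bd}\otimes V_{\bd}$, and let $\omega:\V\to\C$ be the evaluation at the point $(0,0,X)\in\X(\V)$. Then $\omega\circ\varphi=\omega_X$.

Let $\mathfrak a$ be the span of all $\beta_i,\gamma_i$ and $\lv_{\bd}$. For $\alpha\in\mathfrak a$, set $\bar\alpha_{(n)}=\alpha_{(n)}-\delta_{n,-1}\omega(\alpha)$. Let $F^m\subset\V$ be the span of the vectors
$$
\bar\alpha^1_{(-n_1)}\cdots\bar\alpha^j_{(-n_j)}|0\rangle\qquad(n_i\geq1,\ \ n_1+\dots+n_j\geq m).
$$
Then $F^m=\V$ for $m\leq0$, and $F^1=\ker\omega$. Let $V_{N,\leq m}$ be the sum of the components of $V_N$ of weight at most $m$.

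\begin{lem}\label{density lem}
\begin{enumerate}
\item For all $v\in\V$ and $m,n\in\Z$, we have $v_{(n)}F^m\subset F^{m-n-1}$.
\item For all $m\geq0$, we have $\V=\varphi(V_{N,\leq m})+F^{m+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $v=\alpha\in\mathfrak a$. For $n<0$ the claim is clear. For $n\geq0$, move $\alpha_{(n)}$ to the right through a monomial. Its commutator with $\bar\alpha'_{(-j)}$ is a combination of a mode $\alpha''_{(n-j)}$ and a constant, and the constant vanishes unless $j=n$ or $j=n+1$. The claim follows by induction on the length of the monomial. The property in (1) is preserved by derivatives and by normally ordered products, so it holds for all $v$.

(2) For $\xi\in\g$ and $n\geq1$, set $\bar\xi_{(-n)}=\varphi(\xi)_{(-n)}-\delta_{n,1}\tr\xi X$. Expand $\varphi(\xi)(z)-\tr\xi X$ in the fields $\bar\alpha(z)$. By (W1), it is the sum of a linear term $\overline{\ell(\xi)}(z)$, of normally ordered monomials of length at least two, and of monomials containing $\partial\gamma_i$.

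The map $\ell:\g\to\mathfrak a$ is dual to the differential of the map in (W2) at $(0,0,X)$. This differential sends $(U,T,H)\in\uu\oplus\uu^-\oplus\lv_{\bd}$ to $[U,X]+T+H$. By our assumption on $X$ it is bijective, so $\ell$ is bijective.

The $(-n)$-th mode of a monomial without derivatives is a sum of products $\bar\alpha^1_{(i_1)}\cdots\bar\alpha^j_{(i_j)}$ with $\sum_l(i_l+1)=1-n$, in which the negative modes stand on the left. Let $c$ be the number of negative modes. Then $c\geq1$, and by (1) the product raises the filtration by at least $n-1+c$. If $c=1$ and $j\geq2$, then $i_1<-n$. For a monomial containing $\partial\gamma_i$, the same count gives at least $n+1$. Therefore $\bar\xi_{(-n)}F^{m-n}\subset F^m$, and for $v\in F^{m-n}$ we have
$$
\bar\xi_{(-n)}v-\overline{\ell(\xi)}_{(-n)}v\ \in\ \sum_{n<n'\leq m}\ \sum_{\alpha\in\mathfrak a}\bar\alpha_{(-n')}F^{m-n'}+F^{m+1}.
$$
Since $\ell$ is surjective, descending induction on $n$ gives
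$$
F^m=\sum_{n=1}^m\ \sum_{\xi\in\g}\bar\xi_{(-n)}F^{m-n}+F^{m+1}\qquad(m\geq1).
$$
We also have $F^0=\C|0\rangle+F^1$. By induction on $m$ we get $F^m\subset\varphi(V_{N,\leq m})+F^{m+1}$, and (2) follows.
\end{proof}

\subsection{Restriction of ideals}
For ideals $I_i\subset V_{d_i}$, let $K(I_1,\dots,I_r)$ be the kernel of the homomorphism $V_N\to B_{\bd}\otimes\bigotimes_i(V_{d_i}/I_i)$ induced by $\varphi_{\bd}$.

\begin{prop}\label{restr prop}
Let $I\subset V_N$ be an ideal.
\begin{enumerate}
\item If $I\subset K(I_1,\dots,I_r)$, then $\prod_i\X(V_{d_i}/I_i)\subset\X(V_N/I)$.
\item Let $X=\operatorname{diag}(X_1,\dots,X_r)\in\X(V_N/I)$, where different blocks have no common eigenvalue. Then there are ideals $I_i$ such that $I\subset K(I_1,\dots,I_r)$ and $X_i\in\X(V_{d_i}/I_i)$ for all $i$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from (W2).

In (2), we have $\varphi(I)\subset F^1$. Let $v\in I$, $n\in\Z$, and choose $m>|n|$. By Lemma \ref{density lem},
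$$
\varphi(v)_{(n)}\V\subset\varphi(v_{(n)}V_N)+\varphi(v)_{(n)}F^{m+1}\subset F^1.
$$
By skew-symmetry, the spaces $\varphi(v)_{(n)}\V$ span the ideal of $\V$ generated by $\varphi(I)$. So $\omega$ vanishes on this ideal. Since $B_{\bd}$ is an irreducible module over its Weyl algebra of modes, the ideal has the form $B_{\bd}\otimes I'$ for an ideal $I'\subset V_{\bd}$. Thus $\omega_{X_1}\otimes\dots\otimes\omega_{X_r}$ vanishes on $I'$.

Let $S_i\subset V_{d_i}^*$ be the space of functionals $\omega_{X_i}\circ u$ with $u\in U(\widehat\gl_{d_i})$. Its common kernel $I_i$ is an ideal, and $\omega_{X_i}(I_i)=0$. Since $I'$ is an ideal, it is killed by $S_1\otimes\dots\otimes S_r$. This space separates the vectors of $\bigotimes_i(V_{d_i}/I_i)$, so the image of $I'$ there is zero.
\end{proof}

For a bounded composition $\bd$, set
$$
K_{\bd}=\ker\big(V_N\to B_{\bd}\otimes L_{d_1}\otimes\dots\otimes L_{d_r}\big).
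$$
This is a proper ideal, and $V_N/K_{\bd}$ is the submodule generated by the vacuum in the product.

\begin{cor}\label{K cor}
For an ideal $I\subset V_N$ and a bounded composition $\bd$, the following are equivalent:
\begin{enumerate}
\item $I\subset K_{\bd}$;
\item $Z_{\bd}\subset\X(V_N/I)$;
\item $\X(V_N/I)$ contains a semisimple matrix with eigenvalue multiplicities $d_1,\dots,d_r$.
\end{enumerate}
In particular, $K_{\bd}$ does not depend on the order of the parts.
\end{cor}
\begin{proof}
By Proposition \ref{restr prop}(1) and (A1), (1) implies (2). Clearly (2) implies (3). Assume (3). After conjugation, Proposition \ref{restr prop}(2) applies. The ideals $I_i$ are proper, so they lie in the maximal ones, and (1) follows.
\end{proof}

\section{Periodic sequences}\label{seq sec}
\subsection{Strands and layers}
Extend $x\in\C^N$ to a sequence $(x_i)_{i\in\Z}$ by
$$
x_{i+N}=x_i-\psi.
$$
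The numbers $x_i-x_{i+1}$, $i\in\Z/N\Z$, are the values of the $\rho$-shifted highest weight on the affine simple coroots. We call $(x_1,\dots,x_N)$ the {\it window}.

In each coset of $q^{-1}\Z$ which contains entries of $x$, choose one coset $c$ of $\Z$. The entries lying in $c$ form a subsequence $y=(y_j)_{j\in\Z}$, defined up to a shift of the index. We call it a {\it strand} of $x$. Since $p$ and $q$ are coprime, the set of its positions is stable under translation by $qN$, and two such positions are congruent modulo $N$ only if they are congruent modulo $qN$. If there are $n$ positions modulo $qN$, then
\begin{equation}\label{strand}
y_{j+n}=y_j-p.
\end{equation}
We call $n$ the {\it period}. The periods of all strands add up to $N$.

Conversely, any collection of sequences \eqref{strand} in the chosen cosets, with periods adding up to $N$, is the collection of strands of a weight. It suffices to concatenate $n$ consecutive entries from each sequence.

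A {\it layer} of a strand is a subset $C\subset\Z$ such that $C+n=C$ and $y$ is strictly decreasing on $C$. The size of an $n$-periodic subset is the number of its elements modulo $n$. The {\it shape} of the strand is the partition $(d_1,d_2,\dots)$ of $n$ such that $d_1+\dots+d_j$ is the largest size of a union of $j$ layers. By \eqref{strand}, a layer has size at most $p$.

The {\it shape} $\bd(x)$ of $x$ is the union of the shapes of its strands. It is a bounded partition of $N$.

\begin{lem}\label{window lem}
We have $\mu(x)\geq\nu(\bd(x))$.
\end{lem}
\begin{proof}
Let $\bd=\bd(x)$. Choose $j$ layers, in various strands, whose union has size $d_1+\dots+d_j$. View them as sets of positions in $x$, and translate them by $0,N,\dots,(q-1)N$. Each of the $jq$ translates meets the window in a chain, and together they cover $d_1+\dots+d_j$ of its positions. Now use Lemma \ref{Z lem}(3).
\end{proof}

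\subsection{Cells}
Let $W_n$ be the affine symmetric group. It consists of the bijections $w:\Z\to\Z$ with $w(j+n)=w(j)+n$ and $\sum_{j=1}^n(w(j)-j)=0$. It is normalized by $\sigma:j\mapsto j+1$, and acts on sequences by $(wy)_j=y_{w^{-1}(j)}$. Define the shape of $w\in W_n$ as above, using the periodic subsets on which $w$ is increasing.

Every strand is uniquely written as $wy^+$, where $y^+$ is weakly decreasing and $w$ is the longest element in its coset modulo the stabilizer of $y^+$. For $i<j$, we then have $(wy^+)_i>(wy^+)_j$ if and only if $w^{-1}(i)<w^{-1}(j)$. Hence the strand and $w$ have the same shape.

Let $\leq_L$ be the left Kazhdan--Lusztig preorder. Elements of a left cell have the same right descent set, and $uw\leq_Lw$ if the lengths of $u$ and $w$ add \cite{KL}. For a partition $\bd$ of $n$, let $w_{\bd}$ be the longest element of the Young subgroup of type $\bd'$, and let $\Gamma_{\bd}$ be its left cell. We use the following results.
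\begin{itemize}
\item[(C1)] Two elements lie in the same two-sided cell if and only if they have the same shape \cite{Sh}, \cite{L1}.
\item[(C2)] If $u\leq_Lw$ and $u,w$ lie in the same two-sided cell, then they lie in the same left cell \cite{L2}.
\item[(C3)] Every left cell of shape $\bd$ is obtained from $\Gamma_{\bd}$ by a finite sequence of right star operations and conjugations by $\sigma^{\pm1}$ \cite[Chapter 18]{Sh}.
\end{itemize}
See also \cite[Section 2.2]{Xi} for (C1) and (C3). A right star operation is a bijection between left cells which multiplies each element on the right by a simple reflection.

The integral Weyl group $W$ of $x$ is the product of the groups $W_n$ over the strands. Its simple reflections exchange neighbors in a strand. Write $x=wx^+$, where all strands of $x^+$ are weakly decreasing and $w\in W$ is longest in its coset. Let $C_u=\sum_vP_{v,u}(1)\,v$ be the Kazhdan--Lusztig basis of $\Z W$. Let $D_w=\sum_vc_{w,v}\,v$ be the dual family of infinite sums, for the pairing in which $W$ is orthonormal. Since $\psi>0$, the theorem of Kashiwara and Tanisaki \cite{KT} states that
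\begin{equation}\label{KT}
\ch L(wx^+)=\sum_{v\in W}c_{w,v}\ch M(vx^+).
\end{equation}
If $w$ is not longest in its coset, the right hand side is zero, because $D_ws=-D_w$ for a simple reflection $s$ fixing $x^+$.

\subsection{Moves preserving the annihilator}
\begin{lem}\label{twist lem}
Let $1\leq i<N$ and $x_i-x_{i+1}\notin\Z_{>0}$. Write $\ch L(x)=\sum_zc_z\ch M(z)$, and let $s$ be the $i$-th simple reflection. Then there is a module killed by $\Ann L(x)$ whose character is $\sum_zc_z\ch M(sz)$.
\end{lem}
\begin{proof}
We use the twisting functor, cf. \cite{AS}. Let $\alpha$ be the $i$-th simple root, $f\in\g$ a root vector of weight $-\alpha$, and $L=L(x)$. The vectors killed by powers of $f$ form a submodule which does not contain the highest weight vector. So $f$ is injective on $L$. The Ore localization $L_f$ is a smooth $\gh$-module containing $L$.

Let $A$ be a mode of an element of $\Ann L$. Then all $(\operatorname{ad}f)^jA$ are such modes, and they vanish for large $j$. For $v\in L$ and large $m$, we get
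$$
f^{m+n}Af^{-n}v=\sum_j\binom{m+n}{j}\big((\operatorname{ad}f)^jA\big)f^{m-j}v=0.
$$
Thus $\Ann L$ kills $L_f$. Being $G$-stable, it also kills the twist $T$ of $L_f/L$ by a lift of $s$ to $G$.

The module $L_f/L$ is filtered by the spaces $f^{-n}L/L$, with quotients $f^{-n}(L/fL)$. Hence
$$
\ch T=s\big((1-e^{-\alpha})\ch L\big)\sum_{n\geq1}e^{-n\alpha}.
$$
This operation sends $\ch M(z)$ to $\ch M(sz)$. It can be applied term by term, because for $\psi>0$ only finitely many $z$ contribute to each conformal weight.
\end{proof}

\begin{lem}\label{strand lem}
If $x$ and $\tilde x$ have the same strands, up to shifts of indices, then $\Ann L(x)=\Ann L(\tilde x)$.
\end{lem}
\begin{proof}
Consider first the rotation $\tilde x_i=x_{i+1}$. Up to the action of $\pi$, the module $L(\tilde x)$ is the twist of $L(x)$ by a rotation of the affine Dynkin diagram. This automorphism is a composition of an element of $G$ and a spectral flow. Spectral flow replaces the field of $v$ by the field of $\Delta(h,z)v$, where $\Delta(h,z)$ is built from modes of a diagonal matrix $h$, see \cite{Li}. Every ideal is stable under these operations, so the annihilators agree.

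Next, let $\tilde x=sx$, where $s$ is the $i$-th simple reflection of $W_N$ and $x_i-x_{i+1}\notin\Z$. After a rotation, $1\leq i<N$. The reflection $s$ identifies the positive integral roots of $x$ and of $\tilde x$. By \eqref{KT}, the module of Lemma \ref{twist lem} has the character of $L(\tilde x)$, so it is $L(\tilde x)$. This gives one inclusion of annihilators, and the other follows by symmetry.

In general, matching the strands gives an $N$-periodic permutation which takes $x$ to $\tilde x$ and preserves the order of any two entries with integer difference. Write it as a power of $\sigma$ times a reduced word. Each letter of the word exchanges a pair of entries inverted by the permutation, so it is a move of the second kind.
\end{proof}

\begin{lem}\label{cell lem}
Let $x=wx^+$ as above, and let $u\in W$ lie in the left cell of $w$. Then $\Ann L(ux^+)=\Ann L(x)$.
\end{lem}
\begin{proof}
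All elements of the left cell are longest in their cosets, since their right descent sets agree. By the definition of left cells, it suffices to prove $\Ann L(wx^+)\subset\Ann L(ux^+)$ when $u\neq w$ lie in this cell and $C_w$ occurs in $(1+s)C_u$ for a simple reflection $s\in W$.

In this case $sw<w$. So $s$ exchanges two neighbors $y_j\leq y_{j+1}$ in a strand of $x$. By Lemma \ref{strand lem}, we may assume that they are adjacent entries of the window. Lemma \ref{twist lem} gives a module $T$ in category $\mathcal O$ killed by $\Ann L(x)$. Its character is the right hand side of \eqref{KT} with $D_w$ replaced by $sD_w$.

The coefficient of $D_u$ in $sD_w$ equals the coefficient of $C_w$ in $sC_u$, which is not zero. By \eqref{KT}, $L(ux^+)$ is a subquotient of $T$.
\end{proof}

\subsection{Separation of layers}
\begin{prop}\label{sep prop}
Let $x\in\C^N$. There are an ordering $(d_1,\dots,d_r)$ of the parts of $\bd(x)$, distinct numbers $\theta_1,\dots,\theta_r$, and weights $x^{(m)}$, defined for all large integers $m$, with the following properties.
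\begin{enumerate}
\item We have $\Ann L(x^{(m)})=\Ann L(x)$.
\item The window of $x^{(m)}$ is a concatenation of blocks of lengths $d_1,\dots,d_r$, each satisfying the assumption of {\rm(A2)}.
\item The entries of the $i$-th block are $m\theta_i+O(1)$ as $m\to\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
We first treat one strand $wy^+$, of period $n$ and shape $\be=(e_1,\dots,e_l)$. Let $\Gamma$ be the left cell of $w$.

Cut $\{1,\dots,n\}$ into consecutive intervals of lengths $e'_1,e'_2,\dots$. Let $E_i$ be the $n$-periodic set generated by the $i$-th elements of these intervals. It has size $e_i$. Choose integers $t_1>\dots>t_l$ with $\sum_ie_it_i=0$, and define $u_m\in W_n$, $m\geq0$, by
$$
u_m(j)=w_{\be}(j)+nmt_i\qquad(j\in E_i).
$$
Then $u_m$ is increasing on each $E_i$ and decreasing on each interval. A union of $j$ increasing subsets contains at most $j$ elements of each interval. Hence $u_m$ has shape $\be$. Since $u_m$ decreases on the intervals, we also have $u_m\leq_Lw_{\be}$. By (C1) and (C2), $u_m\in\Gamma_{\be}$.

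By (C3), $\Gamma$ contains elements $\tilde u_m=\sigma^hu_mz_m\sigma^{-h}$, where $h$ is fixed and the $z_m$ have bounded length. Set $y=\tilde u_my^+$. Call the $n$-periodic quantity $y_j+pj/n$ the {\it height} of the $j$-th entry. We have
$$
y^+_j=-pj/n+O(1),\qquad \tilde u_m^{-1}(j)=u_m^{-1}(j-h)+O(1).
$$
Therefore the entries of $y$ form $l$ periodic clusters of sizes $e_1,\dots,e_l$, with heights $pmt_i+O(1)$.

In any layer, the heights differ by less than $p$. So, for large $m$, each layer lies in one cluster. Since $y$ has shape $\be$, it is a union of $l$ layers. It follows that each cluster is a layer.

Now sort $(y_1,\dots,y_n)$ by exchanging neighbors from different clusters, until each cluster occupies an interval. During this process every height changes by less than $p$. So the clusters remain layers, every layer stays inside a cluster, and the shape remains $\be$. Each step replaces a longest coset representative $v$ by another one, $sv$. These two are comparable for $\leq_L$, so by (C1) and (C2) we stay in $\Gamma$.

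Do this for every strand. Shifting the index of a strand by $nm\tau$, $\tau\in\Z$, subtracts $pm\tau$ from its entries. Choose these shifts so that all numbers $p(t_i-\tau)$, over all strands, are distinct. Concatenating the first $n$ entries of each strand gives $x^{(m)}$. Properties (2) and (3) hold by construction, and (1) follows from Lemmas \ref{strand lem} and \ref{cell lem}.
\end{proof}

\section{Annihilators and associated varieties}\label{var sec}
\subsection{Highest weight modules}
\begin{thm}\label{ann thm}
For every $x\in\C^N$, we have $\Ann L(x)=K_{\bd(x)}$.
\end{thm}
\begin{proof}
Set $I=\Ann L(x)$, and take $\bd$, $\theta_i$ and $x^{(m)}$ from Proposition \ref{sep prop}.

By (A2), the irreducible $V_{\bd}$-module with the same highest weight as $L(x^{(m)})$ is an $L_{\bd}$-module. By (W3), its tensor product with $B_{\bd}$ has $L(x^{(m)})$ as a subquotient. Hence $K_{\bd}\subset I$.

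Let $S$ be the diagonal matrix $\lim_mx^{(m)}/m$. Its eigenvalue multiplicities are $d_1,\dots,d_r$. Let $h$ be a homogeneous $G$-invariant element of $\gr[I]$. By complete reducibility, $h$ is the symbol of a central element of $U(\g)$ lying in $[I]$. The Harish-Chandra polynomial of this element vanishes at all $x^{(m)}$, and its leading term is the restriction of $h$ to diagonal matrices. Thus $h(S)=0$.

The orbit of $S$ is closed. If it were disjoint from $\Var[I]$, some invariant element of $\gr[I]$ would not vanish on it. So $S\in\Var[I]$. By \eqref{Zhu} and Corollary \ref{K cor}, we get $I\subset K_{\bd}$.
\end{proof}

\subsection{Varieties of arbitrary quotients}
\begin{thm}\label{quot thm}
For every ideal $I\subset V_N$, we have
$$
\X(V_N/I)=\bigcup_{\bd:\ I\subset K_{\bd}}Z_{\bd},
$$
where $\bd$ runs over bounded partitions of $N$.
\end{thm}
\begin{proof}
The right hand side lies in the left hand side by Corollary \ref{K cor}.

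Let $X\in\X(V_N/I)$. After conjugation, $X=\operatorname{diag}(c_1+f_1,\dots,c_l+f_l)$, where the $c_i$ are distinct and the $f_i\in\gl_{e_i}$ are nilpotent. By Proposition \ref{restr prop}(2), there are ideals $I_i\subset V_{e_i}$ with $I\subset K(I_1,\dots,I_l)$ and $f_i\in\X(V_{e_i}/I_i)$.

Apply Lemma \ref{nilp lem} to $f_i$ and $I_i$, and let $\bd^i$ be the shape of the resulting weight. By Lemmas \ref{window lem} and \ref{Z lem}(2), we have $f_i\in Z_{\bd^i}$. By Theorem \ref{ann thm}, we have $I_i\subset K_{\bd^i}$, and so $Z_{\bd^i}\subset\X(V_{e_i}/I_i)$.

Let $\bd$ be the concatenation of the $\bd^i$. Proposition \ref{restr prop}(1) gives
$$
Y_{\bd}\subset\prod_iZ_{\bd^i}\subset\X(V_N/I).
$$
Hence $I\subset K_{\bd}$ by Corollary \ref{K cor}. Finally, $X\in\prod_iZ_{\bd^i}\subset Z_{\bd}$.
\end{proof}

\section{Characters}\label{char sec}
It remains to decide which of the ideals $K_{\bd}$ are maximal. For a graded space $A=\bigoplus_{m\geq0}A_m$ with finite-dimensional components, set
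$$
\chi(A;z)=\sum_m\dim A_m\,z^m,\qquad g(A)=\limsup_{t\to0^+}\frac{6t}{\pi^2}\log\chi(A;e^{-t}).
$$

\subsection{Growth of products of layers}
\begin{prop}\label{growth prop}
For every bounded partition $\bd$ of $N$,
$$
g(V_N/K_{\bd})=N^2-\frac1{pq}\sum_i(d_i^3-d_i).
$$
\end{prop}
\begin{proof}
Set $A=V_N/K_{\bd}\subset B_{\bd}\otimes L_{\bd}$, and define
$$
H(z)=\sum_mh_mz^m=\chi(L_{\bd};z)\prod_{n\geq1}(1-z^n)^{-2M},\qquad 2M=N^2-\sum_id_i^2.
$$
By (A3), the limit of $(6t/\pi^2)\log H(e^{-t})$ is the right hand side of the proposition.

For the lower bound, use Lemma \ref{density lem} with a matrix $X$ whose blocks are distinct scalars. Passing from $\alpha_{(n)}$ to $\bar\alpha_{(n)}$ then only translates $r$ polynomial variables in the Heisenberg factors of $L_{\bd}$. So the quotient of $B_{\bd}\otimes L_{\bd}$ by the image of $F^{m+1}$ has dimension $h_0+\dots+h_m$. By the lemma,
$$
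\dim A_0+\dots+\dim A_m\geq h_0+\dots+h_m\qquad(m\geq0).
$$
Multiplying by $z^m$ and summing, we obtain $\chi(A;z)\geq H(z)$ for $0<z<1$.

For the upper bound, note that $B_{\bd}\otimes L_{\bd}$ is the tensor product of a space of graded dimension $H(z)$ and the polynomial ring in the $M$ modes $(\gamma_i)_{(-1)}$ of weight zero. The space $A_m$ is spanned by products of at most $m$ operators $\varphi(\xi)_{(-n)}$ applied to the vacuum. By (W1), each of them raises the degree in these $M$ variables by at most a constant $C$. Hence
$$
\dim A_m\leq(Cm+1)^Mh_m.
$$
For $0<\epsilon<1$ and $0<t<1$, this gives $\chi(A;e^{-t})\leq C_\epsilon\,t^{-M}H(e^{-(1-\epsilon)t})$. Let $t\to0$ and then $\epsilon\to0$.
\end{proof}

\subsection{Comparison of characters}
Write $N=ap+b$ with $0\leq b<p$. Let $\bp=(p^a,b)$, where a zero part is omitted, and let $r=\lceil N/p\rceil$ be the number of parts.

\begin{thm}\label{main thm}
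Let $k=-N+p/q$.
\begin{enumerate}
\item The maximal ideal of $V_N$ is $K_{\bp}$. Thus the Wakimoto homomorphism embeds $L_N=L_k(\sl_N)\otimes\pi$ into $B_{\bp}\otimes L_p^{\otimes a}\otimes L_b$, where $L_0=\C$.
\item We have $\X(L_k(\sl_N))=Z_{\bp}\cap\sl_N$.
\item The module $L(x)$ is an $L_k(\sl_N)$-module if and only if $\bd(x)=\bp$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $I$ be the maximal ideal. Since $0\in\X(V_N/I)$, Theorem \ref{quot thm} shows that $I\subset K_{\bd}$ for at least one bounded partition $\bd$.

Take any such $\bd$. By maximality, $K_{\bd}=I\supset K_{\bp}$. Hence $g(V_N/K_{\bd})\leq g(V_N/K_{\bp})$, and Proposition \ref{growth prop} gives
$$
\sum_id_i^3\geq ap^3+b^3.
$$
If a bounded partition has two non-zero parts smaller than $p$, then moving a box from the smaller one to the larger one strictly increases the sum of cubes. So $\bp$ is the only bounded partition at which this sum is maximal, and $\bd=\bp$.

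This proves (1), and shows that $I$ lies in no other $K_{\bd}$. Now (2) follows from Theorem \ref{quot thm}, and (3) from Theorem \ref{ann thm}.
\end{proof}

\begin{cor}
Let $N\geq2$, $k=-N+p/q$ and $\nu=\nu(\bp)$.
\begin{enumerate}
\item The variety $\X(L_k(\sl_N))$ is irreducible of dimension $N^2-1+r-\sum_j\nu_j^2$.
\item We have $H_f(L_k(\sl_N))\neq0$ if and only if the Jordan type of $f$ is at most $\nu'$.
\item The algebra $L_k(\sl_N)$ is quasi-lisse if and only if $p\geq N$.
\end{enumerate}
\end{cor}
\begin{proof}
The reduction $H_f(L_k(\sl_N))$ is non-zero exactly when $f$ lies in the associated variety \cite{A1}. So (1) and (2) follow from Lemma \ref{Z lem}. The algebra is quasi-lisse exactly when its variety consists of nilpotent matrices \cite{AK}, which happens exactly when $r=1$.
\end{proof}

For $k=-1$, $N\geq3$, we have $\bp=(N-1,1)$, and for $k=-m$, $N=2m$, we have $\bp=(m,m)$. These are the closures of sheets which appear in \cite{AM}. For $N=3$, $p=2$ and $q\geq3$, we get a variety of dimension $7$, in agreement with \cite{JS}.

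For the example in the Introduction, $\bp=(2,2,1)$. Thus the associated variety of $L_{-3}(\sl_5)$ is the closure of the set of traceless diagonalizable matrices with eigenvalue multiplicities $2,2,1$. It has dimension $18$.

\end{document}
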